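\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Nm}{\mathbf{N}}

\def\mm#1#2#3#4{\begin{pmatrix}#1 & #2 \\ #3 & #4\end{pmatrix}}
\def\col#1#2{\begin{pmatrix}#1 \\ #2\end{pmatrix}}

\begin{document}

\begin{abstract}
We exhibit one matrix in $\SL_2(\Z[x_1,\ldots,x_9])$ whose values exhaust
$\SL_2(R)$ for the ring of integers $R$ of every number field. This gives a short
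proof of a theorem of Larsen and Nguyen, with a number of parameters that does not
depend on the field.
\end{abstract}

\title{Nine Parameters for $\SL_2$ over Number Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

For a commutative ring $R$, the group $\SL_N(R)$ is called \emph{polynomially
parametrized} if some $A\in\SL_N(\Z[x_1,\ldots,x_n])$ defines a surjective map
$R^n\to\SL_N(R)$.

Suppose that $R$ is the ring of integers of a number field. For $N\ge 3$, such an
$A$ is supplied by the theorem of Carter and Keller \cite{CK} on bounded generation
by elementary matrices. For $N=2$, the problem was settled in three separate cases.
If $R$ has infinitely many units, bounded elementary generation still holds, by work
of Carter, Keller, and Paige \cite{M} and of Morgan, Rapinchuk, and Sury \cite{MRS}.
The case $R=\Z$ is due to Vaserstein \cite{V}, and the imaginary quadratic case to
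Larsen and Nguyen \cite{LN}.

The proof in \cite{LN} starts from an identity of Vaserstein which cancels certain
square factors from a row of a matrix. It removes the restriction to squares by
three choices of primes in progressions and Hilbert reciprocity, and applies the
result to a factorization of Chebyshev polynomials. It then quotes two arithmetic
lemmas from \cite{CK}, one to make an entry a perfect power, and the other, once for
each ramified prime, to dispose of that power. Nguyen \cite{N} has recently carried
this plan over to function fields.

In this note we give a shorter argument, which treats all number fields at once. One
matrix identity shows that $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$
lies in a fixed polynomial family whenever the multiplicative orders of $a$ modulo
$b$ and modulo $c$ are coprime. One application of Chebotarev's theorem shows that
three elementary operations suffice to make them coprime. We assume only that theorem
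and the basic properties of ray class fields. The papers above contribute ideas,
credited where they occur, but the proof quotes none of their results.

Set
$$L(t)=\mm 10t1,\qquad U(t)=\mm 1t01,$$
$$\Phi(x,y,z)=\mm{1-xyz}{x^3z}{-y^3z^2}{1+xyz+x^2y^2z^2}.$$
The matrix $\Phi$, a relative of Cohn's non-elementary matrix \cite{C}, has
determinant $(1-x^3y^3z^3)+x^3y^3z^3=1$. Given a commutative ring $R$, we write $\cL$,
$\cU$, and $\cF$ for the sets of values of $L$, $U$, and $\Phi$ over $R$. The first
two are groups. If $X,Y\in\SL_2(R)$ have the same first row, then $X\in\cL Y$, and if
they have the same first column, then $X\in Y\cU$.

Our first lemma is a variant of Vaserstein's identity (see \cite{V} or
\cite[Proposition~1.3]{LN}), which concerns $PP^T$ for $P\equiv I\pmod y$. Inserting
$L(2)$ between the two factors shortens the computation and allows $P$ to be any
scalar modulo $y$.

\begin{lem}
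\label{identity}
Let $R$ be a commutative ring, and let $b,c,e,f,y\in R$ satisfy $ef-y^2bc=1$ and
$e\equiv f\pmod y$. If
$$B=\mm e{b}{y^2c}f,\qquad C=\mm e{c}{y^2b}f,$$
then $L(-y)\,B\,L(2y)\,C\,L(-y)\in\cF\cU$.
\end{lem}

\begin{proof}
Put
$$P=\mm e{yb}{yc}f,\qquad \col pq=P\col 11,\qquad J=\mm 0{-1}10.$$
By hypothesis, $q-p=yz$ for some $z\in R$. Since $PJP^T=(\det P)J=J$, we have
$$PL(2)P^T=P\left(J+\mm 1111\right)P^T=\mm{p^2}{pq-1}{pq+1}{q^2},$$
and therefore
$$L(-1)\,P\,L(2)\,P^T L(-1)\col 10=\col{1-p(q-p)}{-(q-p)^2}=\col{1-pyz}{-y^2z^2}.$$
Multiply this equation on the left by $D=\operatorname{diag}(1,y)$, and move $D$ to
the right by means of the relations
$$DL(t)=L(yt)D,\qquad DP=BD,\qquad DP^T=CD.$$
As $D$ fixes the first basis vector, the result is
$$L(-y)\,B\,L(2y)\,C\,L(-y)\col 10=\col{1-pyz}{-y^3z^2},$$
which is the first column of $\Phi(p,y,z)$.
\end{proof}

The idea of raising a matrix to a power adapted to both of its off-diagonal entries
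goes back to Carter and Keller \cite{CK}. In the form used here, only square factors
appear, so Lemma~\ref{identity} is all that is needed.

\begin{prop}
\label{power}
Let $R$ be a commutative ring and $M=\mm abcd\in\SL_2(R)$. If
$$a^s\equiv a\pmod b\qquad\text{and}\qquad a^s\equiv 1\pmod c$$
for some integer $s\ge1$, then $M\in\cL\cF\cU\cL\cU\cL$.
\end{prop}

\begin{proof}
The Cayley--Hamilton theorem gives $x,y\in R$ with
$$M^s=xI+yM=\mm e{yb}{yc}f,\qquad e=x+ya,\quad f=x+yd.$$
Thus the hypotheses of Lemma~\ref{identity} hold, and in its notation
$$B\in\cL\cF\cU\cL\,C^{-1}\cL.$$
Modulo either $b$ or $c$, the matrix $M$ is triangular, so $e\equiv a^s$. Hence
$e=a+bt=1+cu$ for some $t,u\in R$. It follows that $B$ has the same first row as
$ML(t)$, and $C$ has the same first row as $U(c)L(u)$. Therefore $M\in\cL B\cL$ and
$C^{-1}\in\cL\cU\cL$, which gives the result.
\end{proof}

From now on, $R$ is the ring of integers of an arbitrary number field $K$. We write
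$\Nm\fp=|R/\fp|$ for the norm of a prime $\fp$ and $v_\fp$ for its valuation.

We recall two standard theorems; see \cite[Chapters IV and V]{J}. For a nonzero ideal
$\fa\subseteq R$, the ray class group $\Cl_\fa$ is the group of fractional ideals
prime to $\fa$, modulo the ideals $\gamma R$ with $v_\fp(\gamma-1)\ge v_\fp(\fa)$ for
all $\fp\mid\fa$.
\begin{enumerate}
\item[(i)] (Ray class fields.) There is a finite abelian extension $H_\fa/K$,
unramified outside $\fa$, such that sending each prime to its Frobenius element
induces an isomorphism $\Cl_\fa\cong\Gal(H_\fa/K)$. If $\fa'\mid\fa$, then
$H_{\fa'}\subseteq H_\fa$.
\item[(ii)] (Chebotarev.) If $E/K$ is a finite Galois extension, then each element of
$\Gal(E/K)$ is the Frobenius element of infinitely many primes of $E$ unramified
over $K$.
\end{enumerate}
If $v_\fp(\fa)=1$, then the ramification index of $\fp$ in $H_\fa$ divides
$\Nm\fp-1$. Indeed, $\fp$ is unramified in $H_{\fa/\fp}$, and
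$\Gal(H_\fa/H_{\fa/\fp})\cong\ker(\Cl_\fa\to\Cl_{\fa/\fp})$ is a quotient of
$(R/\fp)^\times$.

Fix a prime $\fp_0$ of odd norm, and let $S$ be the finite set consisting of $\fp_0$
and all primes of $R$ dividing $\Nm\fp_0-1$. We call $a\in R$ \emph{admissible} if
$v_\fp(a)=1$ for every $\fp\in S$.

\begin{lem}
\label{disjoint}
Let $a$ be admissible, and let $F=K(\alpha)$, where $\alpha^m=a$ for some $m\ge1$.
Then $F\cap H_{aR}=K$, and $F\cap K(\zeta)=K$ for every root of unity $\zeta$ of
prime power order.
\end{lem}

\begin{proof}
The polynomial $X^m-a$ is Eisenstein at each $\fp\in S$, so $\fp$ is totally ramified
in $F$ and in every intermediate field. Hence, for any finite Galois extension $E/K$,
the degree $[F\cap E:K]$ divides the ramification index in $E$ of each $\fp\in S$.

For $E=H_{aR}$, this degree therefore divides $\Nm\fp-1$ for all $\fp\in S$. These
integers have no common prime factor, because a rational prime dividing $\Nm\fp_0-1$
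lies under some $\fp\in S$ and so divides $\Nm\fp$.

For $E=K(\zeta)$, note that $S$ contains both $\fp_0$ and a prime over $2$. These
have different residue characteristics, so at least one is unramified in $E$.
\end{proof}

We now apply Chebotarev's theorem to a ray class field and a radical extension
together. This technique is used in \cite{CW} and \cite{MRS}, with a unit in the
place of $a$.

\begin{prop}
\label{order}
Let $a$ be admissible, let $c_0\in R$ satisfy $aR+c_0R=R$, and let $n$ be a positive
integer. Then there is a nonzero $c\in R$ with $c\equiv c_0\pmod a$ such that the
order of $a$ in $(R/cR)^\times$ is prime to $n$.
\end{prop}

\begin{proof}
As $a$ is not a unit, $c_0\neq0$. Put $H=H_{aR}$, and let $\tau\in\Gal(H/K)$
correspond to the class of $c_0R$. Let $\ell$ range over the rational primes dividing
$n$, and let $\zeta_j$ denote a primitive $j$th root of unity. Since
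$[K(\zeta_{\ell^k}):K]\to\infty$ as $k\to\infty$, we can fix $k\ge1$ with
\begin{equation}
\label{count}
\sum_{\ell\mid n}\frac1{[K(\zeta_{\ell^k}):K]}<\frac1{[H:K]}.
\end{equation}
Set $m=n^k$, choose $\alpha$ with $\alpha^m=a$, and let $E=H(\alpha,\zeta_m)$, a
Galois extension of $K$.

By Lemma~\ref{disjoint}, restriction maps $G=\Gal(E/K(\alpha))$ onto $\Gal(H/K)$ and
onto each $\Gal(K(\zeta_{\ell^k})/K)$. The right side of \eqref{count} is thus the
proportion of elements of $G$ which restrict to $\tau$, while the left side is an
upper bound for the proportion which fix some $\zeta_{\ell^k}$. So there exists
$\sigma\in\Gal(E/K)$ with
$$\sigma|_H=\tau,\qquad\sigma(\alpha)=\alpha,\qquad
\sigma(\zeta_{\ell^k})\neq\zeta_{\ell^k}\quad\text{for all }\ell\mid n.$$
By (ii), $\sigma$ is the Frobenius element of a prime $\fQ$ of $E$ not dividing $an$.
Let $\fq=\fQ\cap R$.

The first condition on $\sigma$ says that $\fq$ and $c_0R$ have the same class in
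$\Cl_{aR}$, so $\fq=cR$ for some $c\equiv c_0\pmod a$. The second gives
$\alpha^{\Nm\fq}\equiv\alpha\pmod\fQ$, so the order $r$ of $\alpha$ modulo $\fQ$
divides $\Nm\fq-1$. As $\sigma(\zeta_{\ell^k})=\zeta_{\ell^k}^{\Nm\fq}$, the third
gives $\ell^k\nmid\Nm\fq-1$. Thus each $\ell^k$ divides $m$ but not $r$. The order of
$a=\alpha^m$ modulo $\fq$ is $r/\gcd(r,m)$, which is therefore prime to $n$.
\end{proof}

\begin{thm}
\label{main}
Let $R$ be the ring of integers of a number field. Every element of $\SL_2(R)$ is the
value of
$$L(x_1)\,\Phi(x_2,x_3,x_4)\,U(x_5)\,L(x_6)\,U(x_7)\,L(x_8)\,U(x_9)
\in\SL_2(\Z[x_1,\ldots,x_9])$$
at a point of $R^9$. In particular, $\SL_2(R)$ is polynomially parametrized.
\end{thm}

\begin{proof}
Let $M_0\in\SL_2(R)$ have first row $(a_0,b_0)$. No prime contains both $a_0$ and
$b_0$, so the Chinese remainder theorem gives $t\in R$ such that $b=b_0+a_0t$ lies in
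no $\fp\in S$. Applied modulo the ideals $\fp^2$ for $\fp\in S$, it then gives
$u\in R$ such that $a=a_0+bu$ is admissible. The matrix $M_0U(t)L(u)$ has first row
$(a,b)$; call its lower left entry $c_0$.

Since $a$ is not a unit, $b\neq0$. Let $n$ be the order of $a$ in the finite group
$(R/bR)^\times$. By Proposition~\ref{order}, there is a nonzero $c=c_0+aw$, with
$w\in R$, modulo which $a$ has order $n'$ prime to $n$. Choose $s\ge1$ with
$s\equiv1\pmod n$ and $s\equiv0\pmod{n'}$. Then Proposition~\ref{power} gives
$$L(w)\,M_0\,U(t)\,L(u)=\mm abc{*}\in\cL\cF\cU\cL\cU\cL,$$
and so $M_0\in\cL\cF\cU\cL\cU\cL\cU$.
\end{proof}

\begin{rmk}
At the end of \cite{LN}, Larsen and Nguyen ask whether the number of parameters can
be bounded independently of the number field. Theorem~\ref{main} shows that it can.
For $R=\Z$, it lowers the $46$ parameters of \cite{V} to $9$. When $R^\times$ is
infinite, nine elementary factors already suffice \cite{MRS}. When $R^\times$ is
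finite, no fixed number of them does (see the introduction of \cite{MRS}), so some
non-elementary factor such as $\Phi$ is unavoidable. We do not know whether fewer
than nine parameters would suffice for all number fields.
\end{rmk}

\end{document}
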